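\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\bK}{{\overline{K}}}
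\newcommand{\bk}{{\overline{k}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}

\title{The Verschiebung on the cohomology of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli space of irreducible connections on a $p$-adic curve has the same $\ell$-adic cohomology as the analytic open subspace on which Abe and Yu define Frobenius pullback. With their fixed point formula, this proves Deligne's conjecture that an endomorphism of this cohomology counts the Frobenius-fixed local systems on a curve over a finite field.
\end{abstract}

\maketitle

Let $k$ be a finite field of characteristic $p$ with $q$ elements, let $O=W(k)$, and let $K$ be the fraction field of $O$. Let $X$ be a smooth projective curve over $O$ with geometrically connected fibres of genus $g\ge 2$; every such curve over $k$ has a lift. Fix a prime $\ell\neq p$. The Frobenius endomorphism $\Frob$ of $X_\bk$ permutes the isomorphism classes of irreducible $\overline{\mathbb{Q}}_\ell$-local systems of rank $n$ on $X_\bk$. We write $C_n(m)$ for the number of classes fixed by $\Frob^m$.

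Drinfeld \cite{Dr} for $n=2$, and Yu \cite{Yu} for all $n$, showed that $C_n(m)$ is a finite sum $\sum a_i\beta_i^m$ with $a_i\in\Z$, just as a Lefschetz number would be. Deligne proposed a space whose cohomology should account for this. Let $M_n$ be the coarse moduli scheme over $O$ of semistable connections of rank $n$ and degree zero on $X$ \cite{La}, and let
$$j:M_n^{\irr}\hookrightarrow M_{n,K}$$
be the locus of geometrically irreducible connections. It is smooth of dimension $d=2n^2(g-1)+2$. Once we embed $\bK$ in $\C$, monodromy identifies its complex points with the character variety of irreducible representations of $\pi_1(X(\C))$. Deligne conjectured \cite[Conj. 2.18]{De} (see also \cite[Sec. 4.3]{Ka}) that the cohomology of $M_n^\irr$ has an endomorphism $V^*$ such that
\begin{equation}\label{eq:deligne}
C_n(m)=\sum_i(-1)^i\Tr\big(V^{*m}\mid \HH^i(M^{\irr}_{n,\bK},\Ql)\big)\qquad\text{for all } m\ge1.
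\end{equation}

This $V^*$ should come from Frobenius pullback. However, the Frobenius of $X_k$ lifts only locally, and the Taylor series which glue the local pullbacks of a connection usually diverge. Deligne's suggestion was to look for an analytic open subspace on which they converge, and which has the cohomology of the whole space. The case of rank one is studied in \cite{De, Ka}.

Abe and Yu recently constructed a candidate. Let $N_n\subset M_{n,k}$ be the closed set where the $p$-curvature is nilpotent. Let $T_n$ be its tube, that is, the open part of $M_{n,K}^{\mathrm{an}}$ whose points specialize into $N_n$, and let $T_n^{\irr}$ be the irreducible locus in $T_n$. They show that $T_n$ is the locus where the radius of convergence exceeds $p^{-1/(p-1)}$, and that Frobenius pullback defines an \'etale map $V:T_n^\irr\to T_n^\irr$. Using the crystalline companions of \cite{Ab}, they prove \cite[Thms. 1.2.1, 1.2.2]{AY}:
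\begin{equation}\label{eq:ay}
C_n(m)=\sum_i(-1)^i\Tr\big(V_!^{m}\mid \HH^i_c(T^{\irr}_{n,\C_p},\Ql)\big).
\end{equation}

To get from (\ref{eq:ay}) to (\ref{eq:deligne}), one has to identify the cohomology of the tube. We do this here, in every rank and every characteristic.

\begin{Theorem}
The restriction map
$$\HH^*(M^{\irr}_{n,\bK},\Ql)\to \HH^*(T^{\irr}_{n,\C_p},\Ql)$$
is an isomorphism.
\end{Theorem}

For the smooth moduli spaces which occur when rank and degree are coprime, comparisons of this kind are due to de Cataldo and Zhang \cite{dCZ}; see also \cite{dCH}. Our $M_n$ is singular, and an irreducible connection can have reducible reduction. We will not study the singularities in mixed characteristic. Instead we build $Rj_*\Ql$, on the generic fibre, out of direct images from smooth $O$-schemes whose cohomology is generated by tautological classes.

Let $Y$ be a separated $O$-scheme of finite type and $Z\subset Y_\bk$ a closed subset. For $G\in D^b_c(Y_\bK,\Ql)$, with nearby cycles $\Psi G$, there is a natural map
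$$R\Gamma(Y_\bK,G)\to R\Gamma(Z,\Psi G|_Z).$$
We say that $Z$ \emph{carries} $G$ if this map is an isomorphism. We use four standard facts, reviewed in the appendix.
\begin{enumerate}
\item[(a)] The complexes carried by $Z$ are closed under shifts, cones and direct summands.
\item[(b)] If $f:Y'\to Y$ is proper, then $f^{-1}Z$ carries $G$ if and only if $Z$ carries $Rf_*G$.
\item[(c)] If $Y$ is smooth over $O$, the map for $G=\Ql$ is the composite $\HH^*(Y_\bK)\to \HH^*(Y_\bk)\to \HH^*(Z)$ of specialization and restriction.
\item[(d)] The Theorem is equivalent to the assertion that $N_n$ carries $Rj_*\Ql$.
\end{enumerate}
All of this is unchanged by a finite unramified extension of $O$, so in the proof we may assume that $X$ has a section $x$. We omit Tate twists.

The variety $M_{n,\bK}$ is irreducible \cite[Thm. 11.1]{Si1}. Write $\IC_n$ for its intersection complex. A \emph{type} $\tau$ is a list of pairs of positive integers $(n_1,m_1),\dots,(n_r,m_r)$, taken up to order, with $\sum m_in_i=n$. It determines a map
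$$s_\tau:M_\tau:=M_{n_1}\times\dots\times M_{n_r}\to M_n,\qquad (E_1,\dots,E_r)\mapsto\bigoplus E_i^{\oplus m_i}.$$
This map is finite (see the appendix), and $s_\tau^{-1}N_n=\prod N_{n_i}$. Let $\widetilde S_\tau\subset M_{\tau,\bK}$ be the open set where the $E_i$ are irreducible and pairwise non-isomorphic, and let $S_\tau$ be its image. The sets $S_\tau$ partition $M_{n,\bK}$. The Theorem will follow from two lemmas, which we prove afterwards.

\begin{lemma}\label{lem:carry}
For any $n_1,\dots,n_r$, the set $N_{n_1}\times\dots\times N_{n_r}$ carries $\IC_{n_1}\boxtimes\dots\boxtimes \IC_{n_r}$.
\end{lemma}

\begin{lemma}\label{lem:constant}
For any $n$ and $\tau$, the cohomology sheaves of $\IC_n$ pull back to constant sheaves on $\widetilde S_\tau$.
\end{lemma}

\begin{proof}[Proof of the Theorem]
Put $G_\tau=s_{\tau*}(\IC_{n_1}\boxtimes\dots\boxtimes\IC_{n_r})$. Let $\cT\subset D^b_c(M_{n,\bK},\Ql)$ be the subcategory generated by the $G_\tau$ under shifts, cones and summands. By Lemma \ref{lem:carry}, (a) and (b), the set $N_n$ carries every object of $\cT$. The $G_\tau$ are self-dual, so $\cT$ is stable under Verdier duality. Since $Rj_*\Ql$ is dual to a shift of $j_!\Ql$, it is enough by (d) to show that $j_!\Ql\in\cT$.

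Let $\cD$ consist of the complexes whose cohomology sheaves, pulled back to each $\widetilde S_\sigma$, are iterated extensions of constant sheaves. It is closed under shifts, cones and summands, and it contains $j_!\Ql$. We will show that $\cD\subset\cT$.

First we check that $G_\tau\in\cD$. Let $(W_1,\dots,W_s)\in\widetilde S_\sigma$, with multiplicities $k_1,\dots,k_s$. The points of $M_\tau$ over $\bigoplus W_h^{\oplus k_h}$ are given by $E_i=\bigoplus_h W_h^{\oplus k_{ih}}$, where the $k_{ih}$ are nonnegative integers with
$$\sum_i m_ik_{ih}=k_h,\qquad \sum_hk_{ih}\,\mathrm{rk}\,W_h=n_i.$$
So, up to nilpotents, $\widetilde S_\sigma\times_{M_n}M_\tau$ is a disjoint union of copies of $\widetilde S_\sigma$, one for each such matrix. On each copy, the map to $M_{n_i}$ factors through $\widetilde S_{\sigma_i}$ for some type $\sigma_i$ of rank $n_i$. Lemma \ref{lem:constant} and proper base change now give $G_\tau\in\cD$.

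Next put $e(\tau)=\sum m_i^2$. For nonzero semisimple $E_i$, the algebra $\End(\bigoplus E_i^{\oplus m_i})$ has dimension at least $e(\tau)$, with equality exactly on $\widetilde S_\tau$. Hence $s_\tau^{-1}S_\tau=\widetilde S_\tau$, and the rest of the closed set $s_\tau(M_{\tau,\bK})$ is a union of strata with larger $e$. In particular the union $Y_e$ of the strata with $e(\tau)\geq e$ is closed, and those with $e(\tau)=e$ are open in it. The finite map $u:\widetilde S_\tau\to S_\tau$ is, up to a universal homeomorphism, the quotient by the free action of the permutations preserving $\tau$.

We show by descending induction on $e$ that the objects of $\cD$ supported on $Y_e$ lie in $\cT$. Let $e(\tau)=e$ and let $a$ be the inclusion of $S_\tau$. The cone of
$$a_!u_*\Ql\to G_\tau[-\dim S_\tau]$$
lies in $\cD$ and is supported on $Y_{e+1}$. Therefore $a_!u_*\Ql\in\cT$. If $L$ is a local system on $S_\tau$ such that $u^*L$ is an iterated extension of constant sheaves, then $L$ is a summand of $u_*u^*L$, which is an iterated extension of copies of $u_*\Ql$. Therefore $a_!L\in\cT$. Finally, an object of $\cD$ supported on $Y_e$ is built by shifts and cones from such sheaves $a_!L$ and an object of $\cD$ supported on $Y_{e+1}$.
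\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:constant}]
The statement is topological. By the Riemann--Hilbert correspondence \cite[Prop. 7.8]{Si1}, we may replace $M_n$ by the complex character variety $M^B$ of $\Gamma=\pi_1(X(\C))$.

Let $\rho=\bigoplus\rho_i^{\oplus m_i}$ have type $\tau$, with stabilizer $H=\prod \mathrm{GL}_{m_i}$, and put
$$Q_\rho=\{\eta\in \HH^1(\Gamma,\End\rho)\;:\;\eta\cup\eta=0\}.$$
By the theorem of Goldman and Millson \cite{GM}, \cite[Thm. 10.4]{Si1}, a Luna slice at $\rho$ is formally isomorphic to $Q_\rho$. The isomorphism is $H$-equivariant and is the identity on tangent spaces; for the \'etale form of the statement see \cite[Thm. 5.11]{Da}. The quotient $Q_\rho/\!\!/H$ has the vector space $\HH^1(\Gamma,\End\rho)^H$ as a direct factor, and this factor corresponds to $S_\tau$. So the cohomology sheaves of $\IC_n$ are locally constant along $S_\tau$. It remains to show that their monodromy on $\widetilde S_\tau$ is trivial.

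The preimage of $\widetilde S_\tau$ in $\prod\Hom(\Gamma,\mathrm{GL}_{n_i})$ is smooth and irreducible, and is a $\prod\mathrm{PGL}_{n_i}$-torsor over $\widetilde S_\tau$. If $\kappa$ is its function field, then $\Gal(\bar\kappa/\kappa)$ surjects onto $\pi_1^{\text{\'et}}(\widetilde S_\tau)$. Over $\kappa$ we have tautological absolutely irreducible representations $\rho_i$, and so a $\kappa$-point $\rho=\bigoplus\rho_i^{\oplus m_i}$ of $M^B$. We must show that $\Gal(\bar\kappa/\kappa)$ acts trivially on the stalk of $\IC_n$ there.

We claim that the local model is valid over $\kappa$. Let $(A,\mathfrak m)$ be the completed local ring at $\rho$ of a Luna slice defined over $\kappa$. As $\bar\kappa$ is abstractly isomorphic to $\C$, the model is valid over $\bar\kappa$. Thus $\mathrm{gr}_{\mathfrak m}A=\kappa[Q_\rho]$, and the Euler vector field of the cone gives an $H$-equivariant derivation $A\to A\widehat\otimes\bar\kappa$ which induces the identity on $\mathfrak m/\mathfrak m^2$. Composing with a $\kappa$-linear retraction $\bar\kappa\to\kappa$, we get a derivation of $A$ with the same properties. It acts on $\mathfrak m^i/\mathfrak m^{i+1}$ as multiplication by $i$. Its eigenspaces therefore identify $A$, equivariantly, with the completion of $\mathrm{gr}_{\mathfrak m}A$. This proves the claim. Taking invariants and applying Artin approximation, we find that $(M^B_\kappa,\rho)$ and $(Q_\rho/\!\!/H,0)$ have a common \'etale neighbourhood with residue field $\kappa$.

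The $H$-variety $Q_\rho$ depends only on the $\kappa$-vector spaces $\HH^1(\Gamma,\Hom(\rho_i,\rho_h))$ and their Poincar\'e duality pairings. Choose dual bases for $i\ne h$ and symplectic bases for $i=h$. The equations of $Q_\rho$ then have integer coefficients. So $(Q_\rho/\!\!/H,0)$ is obtained by base change from $\C$, and $\Gal(\bar\kappa/\kappa)$ acts trivially on the stalk of its intersection complex.
\end{proof}

For Lemma \ref{lem:carry} we need a smooth space which sees $\IC_n$. We get one by adding a flag at an auxiliary point, a device also used in \cite{Me1, MS}. Consider quadruples $(t,E,\nabla,F)$, where $t$ is a scalar, $E$ is a bundle of rank $n$ and degree zero, $\nabla:E\to E\otimes\Omega_X(x)$ is a logarithmic $t$-connection, and
$$0=F_0\subset F_1\subset\dots\subset F_n=E_x$$
is a full flag with $(\res\nabla)F_i\subset F_{i-1}$. Call the quadruple \emph{stable} if every $\nabla$-invariant subbundle $0\ne W\ne E$ either has negative degree, or has degree zero and satisfies $W_x\not\subset F_{n-1}$. This is parabolic stability for a generic choice of weights.

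Let $\cP\to\A^1_O$ be the moduli space of stable quadruples. Let $P$ and $P^\Dol$ be its fibres over $t=1$ and $t=0$. We normalize the universal family $\cE$ by asking that $\cE_x/F_{n-1}$ be trivial. If $M_n^{\log}$ denotes the coarse moduli scheme of semistable logarithmic connections of rank $n$ and degree zero, we have maps
$$P\xrightarrow{\ \pi\ }M_n^{\log}\xleftarrow{\ \iota\ }M_n.$$
The map $\iota$ is finite and injective (see the appendix). Put $b=n(n-1)/2$.

\begin{lemma}\label{lem:smooth}
The scheme $\cP$ exists, is quasi-projective, and is smooth over $\A^1_O$ of relative dimension $d+2b$. The map $\pi$ is proper.
\end{lemma}

\begin{proof}
We use the Hecke correspondence of Narasimhan and Ramanan \cite{NR}. The sheaf $E^-=\ker(E\to E_x/F_{n-1})$ is $\nabla$-invariant of degree $-1$. It is stable if and only if $\deg(W\cap E^-)\le-1$ for all $W$ as above, and this is exactly the stability of the quadruple. The flag $F$ induces a full flag in $E^-_x$, from which $(E,F)$ can be recovered. Stable logarithmic $t$-connections of degree $-1$ have a fine quasi-projective moduli scheme \cite{La, dCH}, and $\cP$ is a closed subscheme of the flag bundle over it.

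Deformations relative to $\A^1_O$ are governed by the complex
$$\End_F(E)\xrightarrow{\ \nabla\ }\End^0_F(E)\otimes\Omega_X(x).$$
Here $\End_F$ consists of the endomorphisms preserving the flag, and $\End^0_F$ of those lowering it. This complex is its own Serre dual, and its $\HH^0$ is the scalars by stability. So the trace identifies its $\HH^2$ with $\HH^1(\Omega_X)$. The trace of the obstruction to deforming a quadruple is the obstruction to deforming $\det(E,\nabla)$, which has no pole. That obstruction vanishes, because $t$-connections on line bundles of degree zero form an affine bundle over $\mathrm{Pic}^0\times\A^1$. Hence $\cP$ is smooth over $\A^1_O$, of relative dimension $2-2\chi(\End_F E)=d+2b$.

For properness, take a point of $P$ over the fraction field of a discrete valuation ring, and suppose that its image extends to $M_n^{\log}$. After extending the ring, $E$ has a $\nabla$-stable lattice, by the criterion in the appendix. Extending the flag, we get such a lattice in $E^-$. By Langton's theorem, $E^-$ has a stable model. Since flag bundles are proper, our point extends to $P$.
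\end{proof}

\begin{lemma}\label{lem:bb}
For $Y=P$ and $Y=P^\Dol$, specialization is an isomorphism $\HH^*(Y_\bK)\cong\HH^*(Y_\bk)$. Moreover $P_\bk$ and $P^\Dol_\bk$ have the same Betti numbers.
\end{lemma}

\begin{proof}
We use the stratification by limits, as in \cite{Si2}. Let $\G_m$ act on $\cP$ by scaling $(t,\nabla)$. Langton's theorem, applied to the family $(ct,E^-,c\nabla)$, shows that every point has a limit as $c\to0$. The fixed locus lies in the zero fibre of the Hitchin map of $P^\Dol$, and the Hitchin map is proper \cite{La, dCH}. So the components $\Phi_i$ of the fixed locus are smooth and proper over $O$.

By the Bia\l ynicki-Birula theorem over a base \cite{He}, $\cP$ is stratified by the attracting sets of the $\Phi_i$. Locally on $\Phi_i$, the attracting set is a representation of $\G_m$ with positive weights. The function $t$ has weight one, and $dt$ vanishes nowhere by Lemma \ref{lem:smooth}, so $t$ can be taken as one of the linear coordinates. Thus $P$ and $P^\Dol$ are both stratified by bundles of affine spaces over the $\Phi_i$, of the same ranks.

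It follows that $Rf_!\Ql$ has lisse cohomology sheaves, where $f:Y\to\operatorname{Spec}O$ is the structure map. Since $f$ is smooth, duality shows that $Rf_*\Ql$ also has lisse cohomology sheaves and commutes with base change. This is the first assertion. The group $\HH^i_c$ of each stratum over $\bk$ is pure of weight $i$, so the spectral sequence of the stratification degenerates. This gives the second.
\end{proof}

The \emph{tautological classes} of $P$ or $P^\Dol$ are the K\"unneth components of the Chern classes of $\cE$, together with the classes $c_1(F_i/F_{i-1})$. They generate the rational cohomology ring of $P^\Dol_\C$. This is the parabolic version of Markman's theorem \cite{Ma}; see \cite{LL} and \cite[Thm. 4.1]{Me2}. By Lemma \ref{lem:bb}, they also generate $\HH^*(P^\Dol_\bk)$.

Let $N_P\subset P_\bk$ be the reduced locus of nilpotent $p$-curvature. We will follow the tautological classes through the Cartier transform, as is done for the coprime moduli spaces in \cite{dCMSZ}. The transform is that of Ogus and Vologodsky \cite{OV}, made logarithmic by Schepler \cite{Sc}. We construct it directly, since we need it for all $p$ and $n$.

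\begin{lemma}\label{lem:cartier}
The restriction $\HH^*(P_\bk)\to\HH^*(N_P)$ is an isomorphism, and both rings are generated by tautological classes.
\end{lemma}

\begin{proof}
In this proof everything is over $\bk$. Let $\Fr:X\to X'$ be the relative Frobenius; primes will denote the corresponding objects on $X'$. Let $N'\subset P'^{\,\Dol}$ be the reduced locus of nilpotent Higgs fields.

Cover $X$ by affine open sets $U_1\ni x$ and $U_2\not\ni x$, with functions $z_1,z_2$ such that $z_1$ is a uniformizer at $x$ and $dz_a/z_a$ generates $\Omega_X(x)$ on $U_a$. Fix one chart, with function $z$, and put $\delta=z\,\partial/\partial z$. The $p$-curvature of a logarithmic connection is $\psi=\nabla_\delta^p-\nabla_\delta$. The series
$$f(s)=-(s+s^p+s^{p^2}+\cdots)$$
satisfies $f^p-f=s$. Given a logarithmic Higgs bundle $(E',\theta)$ on $U_a'$ with $\theta=s\,dz'/z'$ and $s^n=0$, define
$$\mathsf C_a(E')=\big(\Fr^*E',\ \nabla_\delta=\delta\otimes1+1\otimes f(s)\big).$$
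Its $p$-curvature is $\Fr^*\theta$, and for $a=1$ its residue is $f(\res\theta)$.

Conversely, let $(E,\nabla)$ have $\psi^n=0$ and nilpotent residue. Then $\Fr_*E=\bigoplus_{i\in\mathbb F_p}E_i$, where $E_i$ is the generalized eigenspace of $\nabla_\delta$, and $zE_{i-1}\subset E_i$. Since $\nabla_\delta$ is nilpotent on $E/zE$, we have $E_i=zE_{i-1}$ for $i\ne0$. Hence $E=\Fr^*E_0$. On $E_0$ the operator $\nabla_\delta$ is nilpotent, so it equals $f(\psi)$. Thus $\mathsf C_a$ is an exact equivalence from logarithmic Higgs bundles with $\theta^n=0$ to logarithmic connections with $\psi^n=0$ and nilpotent residue. The same holds in families.

To glue, let $A$ be the quotient of $\mathrm{Sym}\,T_{X'}(-x')$ by the part of degree at least $n$. Higgs bundles with $\theta^n=0$ are $A$-modules, and $\mathsf C_a(E')=B_a\otimes_AE'$, where $B_a=\mathsf C_a(A)$. On $U_1\cap U_2$ we have $B_2=\mathsf C_1(L)$ for an $A$-module $L$ which is a bundle of rank $n$. Both $B_a$ reduce to the trivial connection modulo $\theta$, so $L/\theta L=\cO$. The overlap is affine, so we can lift $1$ to a generator of $L$, and then $L\cong A$ by rank. We obtain a horizontal isomorphism $B_1\cong B_2$. It is multiplication by a section $v$ of $\Fr^*A$ with $v\equiv1$ modulo $\theta$. Gluing by $v$ gives a global equivalence $\mathsf C$.

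The bundle $\mathsf C(E')$ is $\Fr^*E'$ reglued on the overlap by $v$. Regluing by $1+c(v-1)$, for $c\in\A^1$, deforms one into the other. So, in any family, $\mathsf C(E')$ and $\Fr^*E'$ have the same Chern classes. In particular $\mathsf C$ multiplies degrees by $p$. It also matches invariant subbundles and identifies the fibres at $x'$ and $x$, and $\res\theta$ lowers a flag if and only if $f(\res\theta)$ does. It therefore preserves stability, and gives an isomorphism $N'\cong N_P$. This isomorphism matches the flags, and takes the Chern classes of $\cE$ to those of $(1\times\Fr)^*\cE'$.

Now consider
$$\HH^*(P)\to\HH^*(N_P)\cong\HH^*(N')\cong\HH^*(P'^{\,\Dol}).$$
The last isomorphism holds because the Hitchin map is proper and $\G_m$ contracts its target to the origin. Since $\Fr^*:\HH^*(X')\to\HH^*(X)$ is bijective, the composite maps the span of the tautological classes onto the span of the tautological classes. The scheme $P'^{\,\Dol}$ is a Frobenius twist of $P^\Dol$. So its cohomology is generated by tautological classes and, by Lemma \ref{lem:bb}, has the same dimension as $\HH^*(P)$. Hence the composite is surjective, and therefore bijective.
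\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:carry}]
We first show that a shift of $\iota_*\IC_n$ is a direct summand of $R\pi_*\Ql$. Work over $\bK$, and let $U\subset M_n^{\log}$ be the stable locus. The residue is a section of the rank $b$ bundle $\mathfrak n$ on $P$ of endomorphisms of $\cE_x$ lowering the flag. Let $Z$ be its zero scheme in $\pi^{-1}U$. Every flag in an irreducible connection is stable, so $Z$ is the full flag bundle over $M_n^\irr$. It is smooth, and of codimension $b$ by Lemma \ref{lem:smooth}. Its normal bundle is therefore $\mathfrak n|_Z$, which is the cotangent bundle along the fibres of $Z\to M_n^\irr$.

Pullback, the Gysin map, restriction, and integration along the fibres give maps on $U$:
$$\iota_*(\Ql)_{M_n^\irr}[-2b]\to R\pi_*(\Ql)_Z[-2b]\to R\pi_*(\Ql)_{\pi^{-1}U}\to R\pi_*(\Ql)_Z\to\iota_*(\Ql)_{M_n^\irr}[-2b].$$
The composite is the integral of the Euler class of the cotangent bundle of the flag variety, namely $(-1)^b\,n!$. So we have the desired summand over $U$. By the decomposition theorem \cite{BBD}, $R\pi_*\Ql$ is a sum of shifts of simple perverse sheaves. Hence the intermediate extension of this summand is a summand over all of $M_n^{\log}$.

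Let $N^{\log}\subset M^{\log}_{n,\bk}$ be the closed set where the $p$-curvature is nilpotent. Then $\pi^{-1}N^{\log}=N_P$ and $\iota^{-1}N^{\log}=N_n$. By (c) and Lemmas \ref{lem:bb} and \ref{lem:cartier}, $N_P$ carries the constant sheaf of $P$. By the K\"unneth formula, the same holds for the product of the spaces $P$ of ranks $n_1,\dots,n_r$. Now apply (b) to the product of the maps $\pi$, then (a), and then (b) to the product of the maps $\iota$.
\end{proof}

\begin{remark}
The proof shows that $N_n$ carries every object of $\cD$. In particular $T_n$ has both the cohomology and the intersection cohomology of $M_{n,\bK}$.
\end{remark}

The Theorem transports the pullback by $V$ to an endomorphism $V^*$ of the cohomology of the algebraic moduli space, or equivalently of the irreducible character variety.

\begin{corollary}\label{cor:deligne}
Deligne's conjecture holds: $V^*$ satisfies (\ref{eq:deligne}). Moreover $V^*$ is an endomorphism of the graded ring $\HH^*(M^\irr_{n,\bK},\Ql)$, and it commutes with $\Gal(\bK/K)$.
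\end{corollary}

\begin{proof}
By Poincar\'e duality, the Lefschetz number of $V_!^m$ on $\HH_c^*(T^\irr_{n,\C_p})$ equals that of $V^{*m}$ on $\HH^*(T^\irr_{n,\C_p})$; the passage to $\ell$-adic coefficients is explained in the appendix. So (\ref{eq:deligne}) follows from (\ref{eq:ay}) and the Theorem. The other assertions hold because $V$ is a morphism of analytic spaces over $K$.
\end{proof}

Abe and Yu also pose the problem of understanding the action of $V$ on cohomology, which they expect to be related to the Frobenius action on the cohomology of Higgs moduli spaces \cite[Sec. 1.2.1]{AY}. The Theorem lets us bring the Hodge theory of the character variety to bear on this.

Although $M_n^\irr$ need not have a universal bundle $\cE$, the bundle $\cH=\cE^{\otimes n}\otimes(\det\cE_x)^{-1}$ does descend to $M^\irr_{n,\bK}\times X$. Its Chern character is independent of $x$. Choose a homogeneous basis $e_a$ of $\HH^*(X(\C),\mathbb Q)$ and write
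$$\ch_w(\cH)=\sum_a u_{w,a}\otimes e_a.$$
Let $R_w\subset\HH^*(M^\irr_{n,\bK},\Ql)$ be the span of the products $u_{w_1,a_1}\cdots u_{w_s,a_s}$ with $\sum w_i=w$, and let $R=\sum R_w$. The cohomology has two mixed Hodge structures: one from the moduli of connections, and one from the character variety. Let $\varphi\in\Gal(\bK/K)$ be a geometric Frobenius element.

\begin{corollary}\label{cor:weights}
The ring $R$ is the pure part $\bigoplus_i W_i\HH^i$ for the first Hodge structure. It is preserved by $V^*$, which acts by
$$(V^*\otimes1)\,\ch(\cH)=(1\otimes\Frob^*)\,\ch(\cH).$$
For the second Hodge structure, $R_w$ is spanned by Hodge classes of type $(w,w)$, and
$$\varphi\circ V^*=q^w\quad\text{on }R_w.$$
Thus on the pure part, $V^*$ is the inverse of Frobenius multiplied by the weight grading of the character variety.
\end{corollary}

\begin{proof}
The $u_{w,a}$ are K\"unneth components of Chern classes of an algebraic bundle, so they are pure. Conversely, the proof of Lemma \ref{lem:carry} gives a surjection of mixed Hodge structures
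$$\HH^{i+2b}(\pi^{-1}U)\to\HH^i(M_n^\irr)(-b),$$
by restriction to $Z$ and integration along the fibres. So every pure class on $M_n^\irr$ comes from a pure class on $\pi^{-1}U$, and hence from a class on $P$. By Lemma \ref{lem:cartier}, that class is a polynomial in tautological classes. On $Z$, these are polynomials in the $u_{w,a}$ and the differences of the Chern roots of $\cE_x$. The fibre integral of such a polynomial lies in $R$.

To compute $V^*$, let $P_0\subset P$ be the zero scheme of the residue, and let $\widehat P_0$ be its formal completion along $P_0\cap N_P$. The universal connection $\cE$ on $\widehat P_0\times X$ is topologically quasi-nilpotent. So its pullbacks by local lifts of $\Frob$ glue, by their Taylor series, to a vector bundle $\cF$ whose reduction is $(1\times\Frob)^*\cE$. The $\ell$-adic Chern classes on the generic fibre of a bundle on a formal scheme are pulled back, by specialization, from those of its reduction. Hence
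$$\ch(\cF)=(1\otimes\Frob^*)\,\ch(\cE)$$
on the generic fibre. Since $\pi$ is proper, the generic fibre of $\widehat P_0$ contains the flag bundle over $T_n^\irr$, and there $\cF$ is the family which defines $V$. Pullback to a flag bundle is injective on cohomology, so the first formula follows.

The Chern character is Galois equivariant, so $(\varphi\otimes\Frob^*)\,\ch_w(\cH)=q^w\ch_w(\cH)$. Together with the first formula, this gives $\varphi V^*u_{w,a}=q^wu_{w,a}$. Both $\varphi$ and $V^*$ are multiplicative, so $\varphi V^*=q^w$ on $R_w$.

Finally, Shende proved that on the stack of local systems on $X(\C)$, every K\"unneth component of a characteristic class of degree $2w$ of the universal bundle is a Hodge class of type $(w,w)$ \cite{Sh}. The irreducible locus of this stack is a $\G_m$-gerbe over the irreducible character variety, so pullback to it is injective on rational cohomology. Hence $u_{w,a}$ has type $(w,w)$.
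\end{proof}

\begin{remark}
The fixed point formula (\ref{eq:ay}), on which Corollary \ref{cor:deligne} depends, is due to Abe and Yu; the proof of the Theorem does not use it. Corollary \ref{cor:weights} determines $V^*$ only on the pure part, where it shows that $V^*$ is invertible and depends only on the action of $\Frob$ on $\HH^*(X_\bk)$. We have not computed $V^*$ on the rest of the cohomology, and we do not treat punctured curves.
\end{remark}

\subsection*{Appendix: review of nearby cycles and lattices}

We collect here the standard material used above.

Let $\overline O$ be the integral closure of $O$ in $\bK$, and let $\bar\jmath:Y_\bK\to Y_{\overline O}$ be the inclusion. Then $\Psi G$ is the restriction of $R\bar\jmath_*G$ to $Y_\bk$. The map in the definition of ``carries'' is the restriction
$$R\Gamma(Y_\bK,G)=R\Gamma(Y_{\overline O},R\bar\jmath_*G)\to R\Gamma(Z,\Psi G|_Z).$$
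It is a natural transformation of exact functors, which gives (a). Fact (b) is proper base change. Fact (c) holds because $R\bar\jmath_*\Ql=\Ql$ when $Y$ is smooth.

Let $\Lambda=\Z/\ell^\nu$. For a constructible complex $G$ of $\Lambda$-modules, Berkovich identifies $R\Gamma(Z,\Psi G|_Z)$ with the cohomology of $G^{\mathrm{an}}$ on the tube of $Z$ over $\C_p$, and the map above with restriction to the tube \cite[Cor. 3.5]{Be2}. Also, $Rj_*\Lambda$ commutes with analytification \cite{Be1}. Therefore
$$R\Gamma(T^\irr_{n,\C_p},\Lambda)=R\Gamma(N_{n,\bk},\Psi Rj_*\Lambda),$$
and this is a perfect complex. As usual, $\HH^*(T^\irr_{n,\C_p},\Ql)$ is obtained by taking the limit over $\nu$ and inverting $\ell$. This gives (d). The \'etale cohomology of the tube is the same in the theories of Berkovich and Huber \cite[Sec. 8.3]{Hu1}.

The space $T_n^\irr$ is smooth and $V$ is \'etale. So Poincar\'e duality \cite[Sec. 7.5]{Hu1} identifies $V^*$ with the transpose of $V_!$, and their powers have the same Lefschetz numbers with coefficients in $\Lambda$. To pass to $\Ql$, recall that $V$ replaces the radius of convergence by its $q$-th root, and that the locus of radius at least $\alpha$ in $T_n$ is quasi-compact for $\alpha>p^{-1/(p-1)}$ \cite[Secs. 1.2, 1.3]{AY}. So the image of $V$ lies in a quasi-compact open set $T'\subset T_n$. The Lefschetz number of $V_!^m$, with any coefficients, can then be computed on $R\Gamma_c((T'\cap T_n^\irr)_{\C_p})$. With $\Z_\ell$-coefficients this complex is perfect and compatible with reduction modulo $\ell^\nu$ \cite[Sec. 3]{Hu2}. So the $\ell$-adic Lefschetz number is the limit of those modulo $\ell^\nu$.

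We turn to properness. Let $D$ be a discrete valuation ring over $O$, and let $(E,\nabla)$ be a semistable logarithmic $t$-connection over its fraction field, with $t\in D$. A \emph{lattice} is a vector bundle on $X_D$ extending $E$ and stable under $\nabla$. Langton's theorem, in the form proved by Langer \cite[Sec. 5]{La}, says that if $E$ has a lattice, then it has one with semistable reduction. Conversely, the map from the stack of semistable objects to its GIT quotient satisfies the existence part of the valuative criterion \cite[Thm. A.8]{AHH}. So the point of the coarse moduli scheme defined by $E$ extends to $D$ if and only if $E$ has a lattice over some extension of $D$.

A lattice in a direct sum induces one in each summand, by saturation. A logarithmic lattice in a connection without poles has zero residue. So the maps $s_\tau$ and $\iota$ are proper.\footnote{The product of the coarse moduli schemes agrees with the coarse moduli scheme of the product up to a universal homeomorphism. This does not affect \'etale sheaves, and we ignore it in defining $s_\tau$.} Geometric points of the coarse schemes correspond to collections of Jordan--H\"older factors. Hence $s_\tau$ has finite fibres and $\iota$ is injective, and both maps are finite.

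\end{document}
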